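# Deterministic Incremental Distance Oracles with Linear Stretch

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distance oracle of Thorup and Zwick has stretch $2k-1$ and can be built deterministically in $\tilde O(mn^{1/k})$ time. Much less is known when the edges arrive one at a time and queries are interleaved with them. With total update time $mn^{1/k}$, the known deterministic oracles have stretch that is at least exponential in $k$ or grows with $n$.

We show that linear stretch is possible. For every $k\ge2$ we give a deterministic incremental distance oracle for weighted undirected graphs with stretch $4k-5+\varepsilon$, total update time $mn^{1/k+o(1)}$ and polylogarithmic query time. For $k=2$ the stretch is $3+\varepsilon$ and the time is $mn^{1/2+o(1)}$, which matches the static bound up to lower order terms.

We build on the two tools with which Kirkpatrick, Roditty, Qi and Vassilevska Williams derandomized diameter approximation: a hierarchy of greedy hitting sets, and a set whose balls and clusters are simultaneously small. An adaptive adversary can destroy such a hierarchy with few insertions. We therefore let it fail on a small set of vertices and recurse on the subgraph they induce. This recursion adds nothing to the stretch.

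## 1 Introduction

A distance oracle with *stretch* $\sigma$ answers a query $(u,v)$ with a value between $d(u,v)$ and $\sigma\cdot d(u,v)$. For undirected graphs with $n$ vertices and $m$ edges, Thorup and Zwick [TZ05] achieved stretch $2k-1$ and query time $O(k)$ after $\tilde O(mn^{1/k})$ expected preprocessing time. Roditty, Thorup and Zwick [RTZ05] made their construction deterministic. No construction with this running time and stretch $o(k)$ is known. Under the 3SUM hypothesis there is none with subpolynomial query time [ABF23, JX23].

A long line of work tries to recover this tradeoff in graphs that change. With randomization, stretch $(2k-1)(1+\varepsilon)$ and total update time $mn^{1/k+o(1)}$ are known for partially dynamic graphs; see Chechik [Che18] and Łącki and Nazari [ŁN22], who state their results for deletions. These algorithms assume an *oblivious* adversary, whose updates do not depend on earlier answers. The assumption fails when another algorithm uses the oracle to decide which edges to add, as a greedy spanner algorithm does.

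Haeupler, Long and Saranurak [HLS24] name a deterministic dynamic oracle with the Thorup–Zwick tradeoff as an overarching goal of the area. The known bounds are far from it even in the *incremental* setting, where edges are only inserted, and even with amortization.

Alstrup et al. [ADFSW19] gave a deterministic incremental oracle for distances up to $D$, with total time $O_k(m^{1+1/k}D)$ and stretch exponential in $k$. Chen et al. [CGHPS20] handled all distances, with stretch $(2r-1)^t$ and $\tilde O(m^{1/(t+1)}n^{t/r})$ worst-case time per operation. This gives stretch $k^{O(k)}$ in time $n^{1/k}$. The fully dynamic oracle of [HLS24] has stretch $2^{\mathrm{poly}(k)}$ for that update time. Forster, Nazari and Probst Gutenberg [FNP23] obtained polylogarithmic update time and polylogarithmic stretch. Each of these constructions multiplies the stretch at every level of a hierarchy.

> *Question 1: Is there a deterministic incremental distance oracle with stretch $O(k)$ and total update time $mn^{1/k+o(1)}$?*

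There is also a gap for small stretch. Henzinger, Krinninger and Nanongkai [HKN16] obtain stretch $1+\varepsilon$ in unweighted graphs deterministically in $\tilde O(mn)$ total time. Relaxing the stretch to $3+\varepsilon$ was, to our knowledge, not known to help in sparse graphs if queries must be fast. For stretch $3$, the bound of [CGHPS20] is $\tilde O(\sqrt{mn})$ per operation.

> *Question 2: Can stretch $3+\varepsilon$ be maintained deterministically in about the time $m\sqrt n$ of the static construction?*

### 1.1 Our results

We answer both questions in the affirmative. In this section, weights are polynomially bounded positive integers, $m\ge n$, and $\varepsilon>0$ is a constant.

**Theorem 1.1** (Theorem 5.2 in the body). *For every integer $2\le k\le\log n$ there is a deterministic incremental distance oracle for weighted undirected graphs with stretch $4k-5+\varepsilon$, total update time*
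$$mn^{1/k}\cdot 2^{O(\sqrt{\log n\log\log n})}$$
*and query time $O(k\log^{3/2}n)$. For constants $k\ge2$ and $\gamma>0$, the same stretch is possible with total update time $O(mn^{1/k+\gamma})$ and query time $O(\log\log n)$.*

The oracle can also report a walk whose length is at most its estimate. The following table compares deterministic oracles, for constant $k$.

| Reference | Stretch | Time per insertion | Query time |
|---|---|---|---|
| [ADFSW19], distances $\le D$ | $2^{O(k)}$ | $O(m^{1/k}D)$ amortized | $O(1)$ |
| [CGHPS20] | $k^{O(k)}$ | $O(n^{1/k})$ worst case | $O(n^{1/k})$ |
| [HLS24], fully dynamic | $2^{\mathrm{poly}(k)}$ | $O(n^{1/k})$ worst case | $O(\log\log n)$ |
| [FNP23] | $\mathrm{polylog}\,n$ | $\mathrm{polylog}\,n$ amortized | $O(\log\log n)$ |
| **Theorem 1.1** | $4k-5+\varepsilon$ | $O(n^{1/k+\gamma})$ amortized | $O(\log\log n)$ |

For $k\ge3$ we do not reach the static stretch $2k-1$. We are within a factor of two of it, and closing that gap remains open. Our update times are amortized and never polylogarithmic, so the theorem does not subsume the worst-case guarantees of [CGHPS20, HLS24] or the result of [FNP23].

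### 1.2 From Static Derandomization to Edge Insertions

Our starting point is the work of Kirkpatrick, Roditty, Qi and Vassilevska Williams [KRQV26] on deterministic diameter approximation. They replace random samples by the hierarchy $A_0\supseteq A_1\supseteq\cdots$ of [RTZ05], in which $A_{i+1}$ is a greedy hitting set for the $q\approx n^{1/k}$ nearest $A_i$-vertices of every vertex. Their analysis passes from one level to the next through an intermediate vertex of a shortest path, which the algorithm never has to find.

This hierarchy cannot be kept intact as edges arrive. An adversary can join a fresh vertex to $q$ vertices of $A_i\setminus A_{i+1}$, forcing an addition to $A_{i+1}$. After $O(q|A_i|)$ insertions, $A_{i+1}$ is about as large as $A_i$ was.

Our observation is that a query does not need the whole hierarchy to be intact. It suffices that the hitting property holds at *one* vertex of the shortest path, and the query need not know which. We mark the vertices where the property fails. If a short path has an unmarked vertex, the hierarchy answers the query. Otherwise the path lies in the subgraph induced by the marked vertices, and a recursive copy of the data structure answers it. The path has the same length in that subgraph, so the stretch does not compound.

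When many vertices are marked, we repair all of them at once with greedy hitting sets. Each repair brings every marked vertex noticeably closer to some $A_i$, which can happen only a few times. Hence there are few repairs, and the sets $A_i$ stay small.

On its own, this argument gives stretch about $4k-3$. To reach $4k-5$, and thus $3$ for $k=2$, we use the second tool of [KRQV26]. Their Theorem 1.2 deterministically constructs a set of $O(\frac n\ell\log n)$ vertices whose balls and clusters all have size $O(\ell)$. We prove an incremental counterpart for bounded distances (Theorem 2.3). Both bounds matter here: they let us pay for the ball and cluster entries that insertions make obsolete.

Small clusters originate in the routing scheme of Thorup and Zwick [TZ01], as does the idea of climbing the hierarchy from only one endpoint. That scheme has stretch $4k-5$ for analogous reasons.

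### 1.3 Applications

A deterministic oracle can be used to filter its own input. This gives an *online spanner*, in which each edge is kept or discarded on arrival. It also gives constant amortized update time in graphs that are not too sparse.

**Theorem 1.2** (Theorems 6.1 and 6.2 in the body). *Fix $k\ge2$ and $\gamma>0$. One can deterministically maintain an online $O(k)$-spanner with $O(n^{1+1/k+\gamma})$ edges in total time $O(m+n^{1+2/k+\gamma})$. There is also a deterministic incremental distance oracle with stretch $O(k^2)$, total update time $O(m+n^{1+1/k})$ and query time $O(\log\log n)$.*

Online $(2k-1)$-spanners with constant time per edge are known against an oblivious adversary [Bas08, Elk11]. Running the greedy algorithm with the earlier deterministic oracles loses a factor in the stretch that is exponential in $1/\gamma$ [ADFSW19] or polylogarithmic [GKPZZ26].

**Related work.** Deterministic oracles that support deletions appear in [Chu21, BGS21, KMP24, HLS24], and partially dynamic single-source distances are studied in [HKN18, BGS21, CLMW26]. In static graphs, allowing query time $\tilde O(n^{1/k})$ reduces the stretch to $\frac65k+7$ [CLKR26]. Yan [Yan25] gives another static derandomization of the choice of centers for ball growing.

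## 2 Preliminaries

All graphs are undirected and have positive integer weights and no loops. Parallel edges are allowed, so a weight decrease is an insertion. An *incremental* graph $F$ starts empty and receives edges one at a time. Its vertices are the endpoints of its edges, and they come from a fixed set $V$ of size $n\ge2$. We write $n_F$ and $m_F$ for its final numbers of vertices and edges, so $n_F\le\min(n,2m_F)$.

We write $d_F$, or just $d$, for the current distance. Let $d(v,A)=\min_{a\in A}d(v,a)$, with $d(v,\emptyset)=\infty$, and let $\mathrm{Ball}(v,\rho)=\{x: d(v,x)\le\rho\}$. A set is *growing* if elements are never removed from it. If $A$ is growing and $\Lambda$ is fixed, then $h(v)=\min(d(v,A),\Lambda)$ never increases over time and satisfies $h(u)\le d(u,v)+h(v)$.

We use the word RAM model, where a word holds a distance or an address. Fix an integer $t\ge1$. A dictionary keyed by vertices is stored as a trie of depth $t$ and fan-out $\lceil n^{1/t}\rceil$, with its keys also kept in a linked list. A *lookup* takes $O(t)$ time. Creating or modifying a dictionary takes $O(tn^{1/t})$ time. We measure update costs in *steps*, each consisting of $O(1)$ word and dictionary operations.

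We use the standard greedy hitting set algorithm.

**Lemma 2.1** (Greedy hitting set). *Given $N\le n$ subsets of a set $A\subseteq V$, each of size $q$, one can find in $O(Nq)$ steps a subset of $A$ of size at most $(1+\ln n)|A|/q$ that meets all of them.*

Indeed, the most frequent element meets at least a $q/|A|$ fraction of the remaining sets, and frequencies can be kept in a bucket queue.

The next lemma is an incremental, bounded-distance form of the nearest-sources computation of [RTZ05, LP13], in the spirit of Even–Shiloach trees [ES81].

**Lemma 2.2** (Lists). *Let $F$ be incremental, let $A$ be a growing set of its vertices, and let $q,\Lambda\ge1$ be integers. In $O(m_Fq\Lambda)$ steps in total, one can maintain for every vertex $v$ and integer $0\le\rho\le\Lambda$ a growing set $L(v,\rho)\subseteq A\cap\mathrm{Ball}(v,\rho)$ of size $\min(q,|A\cap\mathrm{Ball}(v,\rho)|)$.*

*Proof.* Form a directed graph on the nodes $(v,\rho)$. It has the arcs $(v,\rho)\to(v,\rho+1)$. For every edge $xy$ of weight $w$, it also has the arcs $(x,\rho)\to(y,\rho+w)$ and $(y,\rho)\to(x,\rho+w)$. We omit arcs that go beyond $\Lambda$. Then $(v,\rho)$ is reachable from $(a,0)$ exactly when $d(a,v)\le\rho$.

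Call a list *full* if it has $q$ elements. A new element $a\in A$ is offered to $(a,0)$. A node accepts an element if its list is not full and does not contain it, and then offers it along all outgoing arcs. When an arc is created, the list at its tail is offered to its head. There are $O(m_F\Lambda)$ arcs, and each carries at most $q$ offers.

Clearly $L(v,\rho)\subseteq A\cap\mathrm{Ball}(v,\rho)$. Once all offers are processed, the list at the head of an arc is full or contains the list at its tail. Suppose $L(v,\rho)$ is not full, and let $a\in A\cap\mathrm{Ball}(v,\rho)$. Follow a path from $(a,0)$ to $(v,\rho)$ backwards. Each list on it is contained in the next one, and hence is not full either. Since $a\in L(a,0)$, we get $a\in L(v,\rho)$. $\square$

With $q=1$, the lemma maintains $h(v)=\min(d(v,A),\Lambda)$. When $h(v)<\Lambda$, the element of $L(v,h(v))$ is a vertex of $A$ nearest to $v$.

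Finally, we state our incremental version of small balls and clusters. It is proved in Section 4.

**Theorem 2.3.** *Let $F$ be incremental and let $D,\ell\ge1$ be integers. One can deterministically maintain a growing vertex set $S$ and a set $\Pi$ of ordered vertex pairs such that after every insertion:*

1. *$|S|=O(\frac n\ell D\log(nD))$.*
2. *Every pair in $\Pi$ is at distance at most $D$. If $u\ne v$, $d(u,v)\le D$ and $d(u,S),d(v,S)>D$, then $(u,v)\in\Pi$.*
3. *Each vertex is the first entry of at most $\ell$ pairs and the second entry of at most $\ell$ pairs.*

*Membership in $\Pi$ takes $O(1)$ lookups. The total cost is $O(m_F\ell D^2)$ steps, and pairs are added to $\Pi$ at most $O(n_F\ell D)$ times.*

## 3 Deterministic $(4k-5)$-Approximation of Short Distances

This section contains the main construction. It handles one distance threshold $D$, at a cost polynomial in $D$. Section 5 reduces the general problem to small thresholds.

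**Theorem 3.1.** *Let $k\ge2$ and $t,D\ge1$ be integers, and let $0<\eta\le1$. There is a deterministic data structure for an incremental graph $F$ with an operation $\mathrm{Test}(u,v)$, for $u\ne v$, that uses $O(kt)$ lookups and*

- *accepts if $d(u,v)\le D$;*
- *rejects if $d(u,v)>(4k-5+2k\eta)D$.*

*For some $Y=n^{1/k+1/t}(D\log n)^{O(1)}(k/\eta)^{O(t)}$, all insertions together take at most $m_FY$ steps. Moreover, at most $nY$ insertions turn a rejected pair into an accepted one.*

*Proof.* Set
$$\Lambda=3kD,\qquad P=\lceil 3k^2/\eta\rceil,\qquad b=\lceil n^{1/t}\rceil,\qquad q=\lceil Pb(1+\ln n)\,n^{1/k}\rceil .$$
Choose $\ell=O(n^{1/k}D\log(nD))$ large enough that Theorem 2.3 gives $|S|\le n^{1-1/k}$. These parameters are the same throughout the recursion.

An *instance of rank $j$* handles an incremental graph with at most $b^j$ vertices. The input is given to an instance of rank $t$. An instance of rank $0$ has no edges and rejects every pair. We now describe an instance of rank $j\ge1$. From here on $F$ denotes its graph, and distances are measured in $F$.

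The instance keeps growing sets $A_1\supseteq\cdots\supseteq A_{k-1}$, all initially empty. The set $A_1$ is the set $S$ of Theorem 2.3, which also supplies $\Pi$. For each $1\le i\le k-1$ we apply Lemma 2.2 to $A_i$ twice, with radius bound $\Lambda$.

- Lists of size $1$ give $h_i(v)=\min(d(v,A_i),\Lambda)$. When $h_i(v)<\Lambda$, they also give a nearest vertex $p_i(v)\in A_i$.
- Lists of size $q$ are denoted $L_i(v,\rho)$. Let $r_i(v)$ be the least $\rho\le\Lambda$ for which $L_i(v,\rho)$ is full, or $\infty$ if there is none.

For $1\le i\le k-2$, call $v$ *crowded at level $i$* if
$$h_{i+1}(v)>r_i(v)+\eta D .$$
In the static hierarchy no vertex is crowded, because $A_{i+1}$ contains one of the $q$ vertices of $A_i$ nearest to $v$.

The instance works in phases. During a phase it keeps a growing set $Z$ of *marked* vertices and a *child* instance of rank $j-1$, which holds the edges of $F[Z]$. When an unmarked vertex $v$ is found to be crowded, we mark it and pick a level $i$ at which it is crowded. We record the current list $L_i(v,r_i(v))$ as its *level-$i$ witness*. The vertex stays marked until the phase ends. Algorithm 1 gives the update procedure.

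> **Algorithm 1: Insert$(e)$ in an instance of rank $j\ge1$**
>
> 1. Add $e$ to $F$. Update $A_1$, $\Pi$ and all lists.
> 2. Mark every unmarked crowded vertex and record its witness.
> 3. If $|Z|>b^{j-1}$, complete the phase:
>    - For $i=1,\dots,k-2$, add to $A_{i+1}$ a greedy hitting set of this phase's level-$i$ witnesses. Update all lists.
>    - Start a new phase with $Z=\emptyset$ and a new empty child. Return to line 2.
> 4. Insert into the child every edge of $F[Z]$ that it does not yet have.

When the procedure ends, every crowded vertex is marked and the child has at most $b^{j-1}$ vertices. For queries, define
$$H_i=D+(i-1)(2+\eta)D\qquad(1\le i\le k-1).$$
Note that $H_i+2D<\Lambda$.

> **Algorithm 2: Test$(u,v)$**
>
> 1. If $u$ or $v$ is not a vertex of $F$, reject.
> 2. If $(u,v)\in\Pi$, accept.
> 3. For $i=1,\dots,k-1$ and $(x,y)\in\{(u,v),(v,u)\}$: if $h_i(x)\le H_i$ and $p_i(x)\in L_i(y,h_i(x)+D)$, accept.
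> 4. Return the child's answer to Test$(u,v)$.

**Correctness:** We first bound the number of phases. This also shows that Algorithm 1 terminates.

**Claim 3.2.** *In any instance, each vertex is marked in at most $P$ completed phases, and at most $Pb$ phases are completed.*

*Proof.* The sum $\sum_{i=2}^{k-1}h_i(v)$ lies in $[0,k\Lambda]$ and never increases. Suppose $v$ is marked with witness $L_i(v,\rho)$. At that moment $h_{i+1}(v)>\rho+\eta D$. When the phase is completed, $A_{i+1}$ meets the witness, so $h_{i+1}(v)\le\rho$. Thus the sum drops by more than $\eta D$ during the phase. This can happen at most $k\Lambda/(\eta D)\le P$ times.

The instance has at most $b^j$ vertices, and every completed phase marks more than $b^{j-1}$ of them. The second assertion follows. $\square$

**Claim 3.3.** *At all times, $|A_i|\le n^{1-i/k}$ for $1\le i\le k-1$. In particular, $|A_{k-1}|<q$.*

*Proof.* The case $i=1$ holds by the choice of $\ell$. Suppose the bound always holds for $A_i$. By Lemma 2.1, a completed phase adds at most $(1+\ln n)n^{1-i/k}/q$ vertices to $A_{i+1}$. Claim 3.2 then gives
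$$|A_{i+1}|\le Pb\,(1+\ln n)\,n^{1-i/k}/q\le n^{1-(i+1)/k}.$$
Finally, $|A_{k-1}|\le n^{1/k}<q$. $\square$

The next lemma is the reason that the recursion does not increase the stretch.

**Lemma 3.4.** *Suppose $u\ne v$, $d(u,v)\le D$, and some shortest $u$–$v$ path contains an unmarked vertex $z$. Then line 2 or line 3 of Algorithm 2 accepts.*

*Proof.* If $d(u,A_1)$ and $d(v,A_1)$ both exceed $D$, then $(u,v)\in\Pi$. Otherwise, since line 3 tries both orders, we may assume that $h_1(u)\le D=H_1$.

Suppose that $h_i(u)\le H_i$ and that line 3 does not accept at level $i$. We show that $i\le k-2$ and $h_{i+1}(u)\le H_{i+1}$. By induction, line 3 must then accept at some level.

Let $\rho=h_i(u)+D$. The vertex $p_i(u)$ belongs to $A_i\cap\mathrm{Ball}(v,\rho)$ but not to $L_i(v,\rho)$, so this list is full. Hence $|A_i|\ge q$, and Claim 3.3 gives $i\le k-2$.

All $q$ elements of the list are within distance $\rho+d(z,v)\le H_i+2D<\Lambda$ of $z$. Therefore $r_i(z)\le\rho+d(z,v)$. Since $z$ is unmarked, it is not crowded, and so
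$$h_{i+1}(z)\le\rho+d(z,v)+\eta D .$$
Using $d(u,z)+d(z,v)\le D$, we obtain
$$h_{i+1}(u)\le d(u,z)+h_{i+1}(z)\le\rho+D+\eta D\le H_i+(2+\eta)D=H_{i+1}.\qquad\square$$

We now prove both guarantees of Test by induction on the rank. They are trivial for rank $0$.

Suppose $d(u,v)\le D$, and fix a shortest path. If it has an unmarked vertex, Lemma 3.4 applies. Otherwise the whole path lies in $F[Z]$. Then $d_{F[Z]}(u,v)\le D$ and the child accepts.

Conversely, suppose that Test accepts. If line 2 accepts, then $d(u,v)\le D$. If line 3 accepts, then going through $p_i(x)$ gives
$$d(u,v)\le 2h_i(x)+D\le 2H_{k-1}+D=\bigl(4k-5+2(k-2)\eta\bigr)D .$$
If the child accepts, the required bound holds in $F[Z]$ by induction, and hence also in $F$.

**Runtime:** A test visits at most $t+1$ instances and makes $O(k)$ lookups in each.

Consider the work of one instance, excluding its children. Theorem 2.3 costs $O(m_F\ell D^2)$ steps, and the lists cost $O(km_Fq\Lambda)$ steps. A vertex can become crowded only when some $r_i(v)$ decreases. Line 2 of Algorithm 1 therefore examines only vertices whose lists have changed and vertices that have just been unmarked.

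Each marking of $v$ costs $O(\deg(v)+q+k)$ steps. This covers finding its edges in $F[Z]$, its share of completing the phase, and examining it again afterwards. By Claim 3.2, a vertex is marked at most $P+1$ times. The instance thus spends $O(m_FQ)$ steps, where
$$Q=\ell D^2+kq\Lambda+P(q+k)=n^{1/k+1/t}(kD\log n/\eta)^{O(1)} .$$

Claim 3.2 also shows that each vertex and each edge of an instance is passed to at most $P+1$ of its children. Summed over all instances ever created, the numbers of vertices and edges are therefore $O((P+1)^t)$ times those of the input. This proves the bound on the number of steps, with $Y=O(Q(P+1)^t)$.

Finally, suppose an insertion turns a rejected pair into an accepted one. Then, in the instance that now accepts it, either a pair was added to $\Pi$ or one of the lists gained an element. An instance undergoes $O(n_F(\ell D+kq\Lambda))=O(n_FQ)$ such changes. Summing over all instances gives at most $nY$. $\blacksquare$

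## 4 Incremental Small Clusters

The static construction of [KRQV26] repeatedly adds hitting sets until no large cluster remains. Under insertions we also have to bound the number of entries that are *ever* stored, since a ball can fill and empty many times. We do so by restoring both size bounds as soon as either is violated. A deleted entry is then charged to its ball or to its cluster, according to the reason for its deletion.

*Proof of Theorem 2.3.* We ignore an edge if its weight exceeds $D$, or if it is no lighter than an earlier parallel edge. This changes no distance that is at most $D$. Let $\mu\le n^2D$ be the number of edges retained so far. Vertices, degrees and distances below refer to the retained edges.

Using Lemma 2.2, maintain $g(x)=\min(d(x,S),D+1)$ in $O(m_FD)$ steps. Call $u$ *open* if $g(u)=D+1$. A vertex that stops being open never becomes open again. Every pair $(u,x)\in\Pi$ carries an integer label $\lambda(u,x)$ and satisfies
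$$u\text{ is open}\qquad\text{and}\qquad d(u,x)\le\lambda(u,x)<g(x).\tag{1}$$
After each update of $g$, we immediately delete the pairs that violate (1).

Define the ball $B(x)=\{u:(u,x)\in\Pi\}$, the cluster $C(u)=\{x:(u,x)\in\Pi\}$, and $\mathrm{vol}(u)=\sum_{x\in C(u)}\deg(x)$. Let $\Delta=\ell(1+\mu/n)$, which never decreases. Call $u$ *heavy* if $|C(u)|>\ell$ or $\mathrm{vol}(u)>\Delta$.

**Algorithm:** To *promote* a vertex is to add it to $S$ and update $g$. To *balance* is to repeat the following until neither case applies:

- If some vertex is heavy, promote it.
- Otherwise, if some $x$ has $|B(x)|>\ell$, promote $x$.

Promotions only delete pairs, so they create no new violations.

Labels spread through a queue of offers $(u,x,\lambda)$. When an edge $xy$ of weight $w$ is inserted, we update $g$ and the volumes, and then balance. Next we create the offer $(u,y,\lambda(u,x)+w)$ for each $u\in B(x)$, and symmetrically for $B(y)$. For each endpoint $z$ that is a new vertex, we also create the offer $(z,z,0)$.

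We process offers until the queue is empty. An offer $(u,x,\lambda)$ is accepted if $u$ is open, $\lambda<g(x)$, and the pair $(u,x)$ is absent or has a larger label. On acceptance we store the pair with label $\lambda$ and balance. If the pair is still present, we create the offer $(u,y,\lambda+w)$ for every edge $xy$, where $w$ is its weight.

**Correctness:** Every offered value is the length of a walk, so (1) is maintained. In particular, pairs in $\Pi$ are at distance at most $D$. Property 3 holds after each balancing.

For the rest of property 2, let $u\ne v$ be open with $d(u,v)\le D$. Take a shortest path $u=x_0,\dots,x_r=v$ and put $\lambda_i=d(u,x_i)$. Then
$$g(x_i)\ge g(v)-d(x_i,v)=D+1-d(x_i,v)>\lambda_i .$$
Since $g$ never increases, $u$ has always been open and $g(x_i)>\lambda_i$ has always held.

We show by induction that $(u,x_i)$ received the label $\lambda_i$ and kept it. No smaller label was ever possible, because distances only decrease. So once the offer $(u,x_i,\lambda_i)$ is processed, the pair has this label and is never deleted. For $i=0$, the offer was created when $u$ appeared. The offer for $i+1$ was created when $(u,x_i)$ received the label $\lambda_i$ or when the path edge $x_ix_{i+1}$ was inserted, whichever came later. Hence $(u,v)\in\Pi$.

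To bound $|S|$ we count promotions of three kinds. By (1), promoting $u$ decreases $g(x)$ by at least $1$ for every $x\in C(u)$.

- *A vertex $x$ is promoted because $|B(x)|>\ell$.* All vertices of $B(x)$ stop being open. This happens at most $n/\ell$ times.
- *A vertex $u$ is promoted because $|C(u)|>\ell$.* The sum $\sum_xg(x)$ drops by more than $\ell$. Each new vertex adds at most $D+1$ to this sum, so this happens at most $n(D+1)/\ell$ times.
- *A vertex $u$ is promoted because $\mathrm{vol}(u)>\Delta$.* The sum $\Phi=\sum_x\deg(x)g(x)$ drops by more than $\Delta$. Each edge adds at most $2(D+1)$ to $\Phi$. Consider the period in which $2^a\le1+\mu/n<2^{a+1}$. By its end, less than $2(D+1)\cdot 2^{a+1}n$ has been added to $\Phi$. Each such promotion during the period removes more than $2^a\ell$, so there are at most $4(D+1)n/\ell$ of them. There are $O(\log(nD))$ periods.

This proves property 1, and it also shows that balancing terminates.

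**Runtime:** A *lifetime* is a maximal interval during which a pair $(u,x)$ is in $\Pi$. During a lifetime the label takes at most $D+1$ values, and each causes at most $\deg(x)$ offers. Each edge inserted at $x$ causes one more offer and one update of $\mathrm{vol}(u)$. A lifetime therefore costs $O(D\deg(x))$ steps, with the degree measured at its end. We distinguish two types.

*Type 1: the pair is never deleted, or it is deleted after an update of $g$ that decreases $g(x)$.* We always have $|B(x)|\le\ell+1$, and $g(x)$ decreases at most $D+1$ times. So each $x$ has $O(\ell D)$ such lifetimes. Their total cost is $O(m_F\ell D^2)$.

*Type 2: the pair is deleted because $u$ stops being open, while $g(x)$ is unchanged.* For each $u$, all these deletions happen at a single moment. We claim that $|C(u)|\le\ell$ and $\mathrm{vol}(u)\le\Delta+2$ at that moment.

No vertex was heavy after the last completed balancing. Since then, at most one edge has been inserted or one offer has been accepted. An edge adds at most $2$ to $\mathrm{vol}(u)$ and nothing to $C(u)$. If an accepted offer made $u$ heavy, then $u$ was the only heavy vertex and was promoted at once. In that case all its current lifetimes are of type 1. This proves the claim.

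There are thus at most $n_F\ell$ lifetimes of type 2. Since $n_F\le\min(n,2m_F)$, their total cost is
$$O\bigl(Dn_F\,\ell(1+m_F/n)\bigr)=O(m_F\ell D).$$

To find the pairs that violate (1), we scan $B(x)$ when $g(x)$ decreases, and $C(u)$ when $u$ stops being open. Balancing examines only vertices whose counters have just increased. These costs are within the bounds above. The total number of lifetimes is $O(n_F\ell D)$, as required. $\blacksquare$

## 5 New Incremental Distance Oracles

### 5.1 Halving Distances

To use Theorem 3.1 for all distances, we repeatedly halve the weights. Rounding introduces an error on every edge of a path, so we first add shortcuts that reduce the number of edges.

The ingredients of this step are known. The shortcuts follow the constructions of hopsets and near-additive emulators [Coh00, EP04, TZ06]. Centers are chosen by packing disjoint balls online, as in [ADFSW19]. Distance scales are stacked as in [HKN18, ŁN22, HLS24]. We give a full proof of the deterministic incremental statement that we need.

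**Lemma 5.1.** *Let $K\ge6$ and $t\ge1$ be integers. Given an incremental graph $F$, one can deterministically maintain an incremental graph $F'$ on the same vertices such that, for all $u,v$,*
$$d_F(u,v)\le 2d_{F'}(u,v)\le(1+15/K)\,d_F(u,v)+15K^{t-1}.$$
*The graph $F'$ has $m_F+O(tK^tn^{1+1/t})$ edges, and the total cost is $O(tK^tn^{1/t}m_F)$ steps.*

*Proof.* Let $s=\lfloor n^{1/t}\rfloor+1$ and $R_i=3K^{i+1}$. We maintain growing sets $X_0,\dots,X_{t-1}$, where $X_0$ contains all vertices of $F$. For each $X_i$, Lemma 2.2 maintains lists $N_i(v,\rho)$ of size at most $s$, for $\rho\le R_i$.

Call $v$ *$i$-dense* if $N_i(v,R_i)$ is full. A full list never changes. When $v$ becomes $i$-dense for some $i\le t-2$, we check whether this list is disjoint from $N_i(v',R_i)$ for all $v'\in X_{i+1}$. If so, we add $v$ to $X_{i+1}$. The check takes $O(s)$ steps if we store the union of those lists.

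Whenever a vertex $c\ne v$ enters $N_i(v,\rho)$, we create a *shortcut* $vc$ of weight $\rho$. The graph $F'$ consists of the edges of $F$ and all shortcuts, with each weight $w$ replaced by $\lceil w/2\rceil$.

**Correctness:** A shortcut is never shorter than the distance between its endpoints. This gives $d_F\le2d_{F'}$. Below, $d$ stands for $d_F$.

By disjointness, $|X_{i+1}|\le|X_i|/s$. Hence $|X_{t-1}|\le n/s^{t-1}<s$, and no vertex is $(t-1)$-dense. Also, the full list of an $i$-dense vertex meets the full list of some vertex of $X_{i+1}$. So every $i$-dense vertex is within distance $2R_i=6K^{i+1}$ of $X_{i+1}$.

Fix a vertex $x$, and let $i=i(x)$ be the least level at which $x$ is not dense. There is a vertex $c\in X_i$ with $d(x,c)\le6K^i$; for $i=0$ take $c=x$. For any $y$ with $d(x,y)\le K^{i+1}$, we have $d(y,c)\le R_i$ and
$$\mathrm{Ball}(y,d(y,c))\subseteq\mathrm{Ball}(x,2K^{i+1}+6K^i)\subseteq\mathrm{Ball}(x,R_i).$$
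The last ball has fewer than $s$ vertices of $X_i$, so $c\in N_i(y,d(y,c))$. This also applies to $y=x$. Thus at most two shortcuts lead from $x$ to $y$ through $c$, and their total weight before rounding is at most $d(x,y)+12K^i$.

Now follow a shortest path from $u$ to $v$, starting at $x=u$. Let $i=i(x)$, and let $y$ be the last vertex of the path with $d(x,y)\le K^{i+1}$. Move to $y$ using the shortcuts above. If $y\ne v$, take the next path edge to a vertex $x'$ and continue from there.

Since $2\lceil w/2\rceil\le w+1$ and $d(x,x')>K^{i+1}$, each round of the latter kind gives
$$2d_{F'}(x,x')\le d(x,x')+12K^i+3\le(1+15/K)\,d(x,x').$$
A final round with $y=v$ has additive error at most $12K^{t-1}+2\le15K^{t-1}$. Summing over the rounds proves the upper bound.

**Runtime:** Each of the $t$ list structures costs $O(m_FsK^t)$ steps and creates $O(nsK^t)$ shortcuts. $\blacksquare$

### 5.2 The $(4k-5+\varepsilon)$-Approximate Oracle

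**Theorem 5.2.** *Let $k\ge2$ and $t\ge1$ be integers, and let $0<\varepsilon\le1$. Let $G$ be an $n$-vertex graph that receives $m$ edge insertions with integer weights in $[1,W]$. There is a deterministic distance oracle for $G$ with stretch $4k-5+\varepsilon$, total update time*
$$(m+n)\,n^{1/k+O(1/t)}K^{O(t)}$$
*and worst-case query time $O(kt^3\log K)$, where $K=\Theta(k\log(nW)/\varepsilon)$. When its estimate is finite, it can report a walk of length at most the estimate in $O(\log(nW))$ time per edge.*

*Proof.* Set
$$\eta=\frac{\varepsilon}{20k},\qquad \sigma=4k-5+2k\eta,\qquad J=\lceil\log_2(nW)\rceil,\qquad K=\lceil30J/\eta\rceil,\qquad D_0=K^t .$$
Let $G_0=G$. For $0\le j<J$, obtain $G_{j+1}$ from $G_j$ by Lemma 5.1.

A *threshold* is a pair $(0,D)$ with $1\le D\le2D_0$, or a pair $(j,D)$ with $1\le j\le J$ and $D_0<D\le2D_0$. Here $D$ is an integer. The *value* of a threshold is $\tau=2^jD$. These values are distinct, and we order thresholds by value. For each threshold $(j,D)$ we run Theorem 3.1 on $G_j$ with parameters $k,t,D,\eta$.

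A query with $u=v$ returns $0$. Otherwise, if the largest threshold rejects $(u,v)$, we return $\infty$. If the smallest accepts, we return $\sigma$. In the remaining case we binary search, keeping a rejecting lower end and an accepting upper end. This finds consecutive values $\tau<\tau'$ such that $\tau$ rejects and $\tau'$ accepts, even if the answers are not monotone. We return $\sigma\tau'$.

**Correctness:** Write $d=d_G(u,v)$ and $d_j=d_{G_j}(u,v)$. Induction with Lemma 5.1 gives
$$d\le2^jd_j\le(1+15/K)^j\bigl(d+15K^{t-1}(2^j-1)\bigr).$$
We have $(1+15/K)^J\le e^{\eta/2}\le1+\eta$ and $15K^{t-1}\le\eta D_0/2$. Therefore
$$d\le2^jd_j\le(1+\eta)d+\eta2^jD_0.\tag{2}$$

If a threshold $(j,D)$ of value $\tau$ accepts, then $d\le2^jd_j\le\sigma\tau$. So the estimate is never smaller than $d$.

If it rejects, then $d_j>D$. When $D\le D_0$ we have $j=0$, and so $d\ge\tau+1$. When $D>D_0$, inequality (2) gives $\tau<(1+\eta)d+\eta\tau$, and so $d>(1-2\eta)\tau$.

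In particular, if the largest threshold rejects, then $d>nW$ and the two vertices are disconnected. If the smallest accepts, the answer $\sigma$ is at most $\sigma d$.

It remains to consider the consecutive values $\tau=2^jD$ and $\tau'$. If $D\le D_0$, then $\tau'=\tau+1\le d$. Otherwise $\tau'\le\tau+2^{j+1}\le(1+\eta)\tau$, and hence
$$\tau'\le\frac{1+\eta}{1-2\eta}\,d\le(1+4\eta)d .$$
In both cases the estimate is at most
$$(4k-5+2k\eta)(1+4\eta)\,d\le(4k-5+20k\eta)\,d=(4k-5+\varepsilon)\,d .$$

**Runtime:** Each halving increases the number of edges only additively. Thus every $G_j$ has at most $m+O(JtK^tn^{1+1/t})\le(m+n)n^{1/t}K^{O(t)}$ edges. There are $(J+2)D_0\le K^{t+1}$ thresholds. By Theorem 3.1, each costs $n^{1/k+1/t}K^{O(t)}$ steps per edge. The cost of Lemma 5.1 is within the same bound, and a step takes $O(tn^{1/t})$ time. This gives the stated update time.

A query makes $O(t\log K)$ tests, and each test takes $O(kt^2)$ time.

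**Reporting walks:** Every offer in Lemma 2.2 and in Section 4 corresponds to a walk. This walk is empty, equals the walk of an earlier offer, or extends such a walk by one edge. We store these walks as immutable linked lists, at constant extra cost per offer. Each shortcut keeps the walk of the list entry that created it.

An accepting test at $(j,D)$ then supplies a $u$–$v$ walk in $G_j$ of length at most $\sigma D$. An edge of weight $w$ in $G_{i+1}$ expands into a nonempty walk of length at most $2w$ in $G_i$. Expanding $j\le J$ times gives a walk in $G$ of length at most $\sigma2^jD$. The number of edges never decreases during the expansions, so the time is $O(J)$ per reported edge. $\blacksquare$

To deduce Theorem 1.1, note that its assumptions give $K=O(\log^2n)$. The choice $t=\lceil\sqrt{\log n/\log\log n}\,\rceil$ gives its first statement. A sufficiently large constant $t=\Theta(1/\gamma)$ gives the second.

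## 6 Deterministic Online Spanners and Oracles for Dense Graphs

The last assertion of Theorem 3.1 bounds how often the set of accepted pairs can grow, regardless of the number of edges. We use it to discard most edges on arrival. In this section $W=n^{O(1)}$, and $k\ge2$ and $\gamma>0$ are constants.

**Theorem 6.1.** *There is a deterministic online algorithm that maintains a spanner with $O(n^{1+1/k+\gamma})$ edges in total time $O(m+n^{1+2/k+\gamma})$. Its stretch is $4k-5$ in unweighted graphs and $8k-10$ in weighted graphs.*

*Proof.* Divide the edges into $O(\log n)$ classes according to the most significant bit of their weight. For each class, run Theorem 3.1 with $D=1$, $\eta=1/(4k)$ and a constant $t>3/\gamma$, treating all edges of the class as having weight $1$.

When an edge $uv$ arrives, call Test$(u,v)$ in its class. If the test accepts, discard the edge. Otherwise keep the edge and insert it into the structure of its class.

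**Correctness:** Suppose $uv$ is discarded. Its endpoints are then joined by a path of kept edges of the same class. This path has at most $4k-5+\frac12$ edges, and hence at most $4k-5$. Each of them has less than twice the weight of $uv$, and the same weight if the graph is unweighted. This proves the stretch bounds.

Inserting a kept edge turns its pair of endpoints from rejected to accepted. Each class therefore keeps at most $nY=\tilde O(n^{1+1/k+1/t})$ edges.

**Runtime:** A test takes constant time. Inserting all kept edges takes $\tilde O(nY\cdot Y\cdot n^{1/t})=\tilde O(n^{1+2/k+3/t})$ time. $\blacksquare$

**Theorem 6.2.** *There is a deterministic incremental distance oracle with stretch $O(k^2)$, total update time $O(m+n^{1+1/k})$ and query time $O(\log\log n)$.*

*Proof.* Apply Theorem 6.1 with $3k$ in place of $k$ and $\gamma=1/(6k)$. In $O(m+n^{1+5/(6k)})$ time it maintains a growing $O(k)$-spanner with $O(n^{1+1/(2k)})$ edges. Insert these edges into the oracle of Theorem 1.1 with the same two parameters. This takes $O(n^{1+1/(2k)}\cdot n^{1/(2k)})=O(n^{1+1/k})$ time and multiplies the stretch by $O(k)$. $\blacksquare$
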